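\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bM{\mathbb{M}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}
\newcommand{\nlimsup}{\operatornamewithlimits{\overline{lim}}}

\begin{document}

\title[Strong solutions of It\^o's equations]
{On strong solutions of It\^o's equations: a criterion along trajectories and the case $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a solution of a uniformly nondegenerate It\^o equation is strong if the drift $b$ and the maximal function of $D\sigma$ are square integrable along its trajectories. A small logarithmic divergence at the initial time is allowed, and there is at most one such solution. This yields strong solvability in critical Lebesgue, Morrey, and form-bounded classes and, for almost all starting points, for divergence free drifts in $L_2$. We also show that Krylov's theorem on $D\sigma,b\in L_d$ is false for $d=2$, even if $b=0$ or $\sigma$ is the unit matrix.
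\end{abstract}

\maketitle

\mysection{Introduction}

Let $d\geq1$, $d_1\geq d$, and let $w_t$ be a $d_1$-dimensional Wiener process with respect to a complete filtration $\{\cF_t\}$ on a probability space $(\Omega,\cF,P)$. Given a point $x_0\in\bR^d$ and Borel functions $\sigma$ and $b$ on $[0,\infty)\times\bR^d$, whose values are $d\times d_1$ matrices and $d$-vectors, we study the equation
\begin{equation}\label{sde}
x_t=x_0+\int_0^t\sigma(s,x_s)\,dw_s+\int_0^t b(s,x_s)\,ds .
\end{equation}
A solution is a continuous adapted process for which the last integral converges absolutely and \eqref{sde} holds. It is strong if it is adapted to the completed filtration $\{\cF^w_t\}$ of $w$.

For nondegenerate $\sigma$, A. Zvonkin \cite{Zv} and A. Veretennikov \cite{Ve} obtained strong solutions with $b$ only bounded. N. Krylov and M. R\"ockner \cite{KR} and X. Zhang \cite{Zh} covered subcritical Lebesgue classes. Our starting point is the theorem of Krylov \cite{Kr_W}: if $d\geq3$, the coefficients do not depend on time, and $D\sigma,b\in L_d$, then \eqref{sde} has a unique solution for every $x_0$, and it is strong. The case $d=2$ is named there as open.

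For constant $\sigma$ and $d\geq3$, critical time dependent drifts were treated by M. R\"ockner and G. Zhao \cite{RZ} and, for almost all $x_0$, earlier in \cite{BFGM}. Krylov extended his theorem to Morrey classes (see \cite{Kr_M}, \cite{Kr_book}, \cite{Kr_A}). Small form-bounded drifts are due to D. Kinzebulatov and K. Madou \cite{KM}, small form-bounded $D\sigma$ to S. Boutiah and D. Kinzebulatov \cite{BK}, and both together to D. Luo and G. Zhao \cite{LZ}. All these results require a scale invariant smallness of $b$ and $D\sigma$ near every point. N. Champagnat and P.-E. Jabin \cite{CJ} work instead with bounds on the density of the solution and with Sobolev derivatives of both coefficients. In the negative direction, E. Hess-Childs and K. Rowan \cite{HR} and Luo and Zhao \cite{LZ} found time dependent drifts, singular at $t=0$, for which there is no strong solution. The drift in \cite{LZ} is bounded in $t$ with values in $L_d$.

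We show that it is enough to control the coefficients along the solution itself. Let $g$ be the sum of $|b|$ and the local maximal function of $|D\sigma|$. Our main result implies that every solution with
\begin{equation}\label{energy}
\int_0^T g^2(t,x_t)\,dt<\infty\quad\text{(a.s.) for all }T
\end{equation}
is strong and that there is at most one such solution. No smallness and no summability of $b$ in $x$ are assumed. In particular, for unit $\sigma$ the solution produced by Girsanov's theorem is always strong. By Tsirelson's example \cite{Ts} this is false for drifts depending on the past. We also allow the integral in \eqref{energy} to diverge at $t=0$ like a small multiple of the logarithm. This is what is needed to recover the strong solvability in \cite{Kr_W} and \cite{LZ} for every $x_0$.

Our second result answers the question about $d=2$ in the negative. For example, the planar equation with unit $\sigma$ and with drift equal near the origin to
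$$
b(x)=\frac{-5x+6x^{\perp}}{|x|^2\ln(1/|x|)},\qquad x^\perp=(-x^2,x^1),
$$
has no strong solution for any starting point, although $b\in L_2$.

The main tool is an energy estimate for the two-point motion. It is modeled on the estimates of the derivative of the flow in Section 6 of \cite{Kr_W} and in \cite{BFGM}, with two differences. The terms which are absorbed there by Sobolev's inequality are removed here by killing the process. We also work with finite differences, so that the killing rate is never differentiated. Maximal functions enter as in \cite{CD} and \cite{CJ}, and the initial time is treated in the spirit of Nagumo's uniqueness theorem for ordinary differential equations.

We finish with notation. Repeated indices are summed, $Du$ is the gradient in the space variables, $B_R(x)$ is the open ball, $B_R=B_R(0)$, and $C_R(t,x)=(t-R^2,t+R^2)\times B_R(x)$. The average of $f$ over a set $\Gamma$ is $(f)_\Gamma$, and $\bM f(x)=\sup_{R>0}(|f|)_{B_R(x)}$. Constants denoted by $N$ may change from line to line.

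\mysection{Main results}

Fix $\delta\in(0,1)$ and $R_0\in(0,\infty)$ and put $a=\sigma\sigma^*$. The following is assumed throughout.

\begin{assumption}\label{ass1}
The eigenvalues of $a(t,x)$ lie in $[\delta,\delta^{-1}]$ for all $t,x$, and $\sigma(t,\cdot)\in W^1_{1,{\rm loc}}$ for all $t$.
\end{assumption}

Set
$$
Mf(t,x)=\sup_{R\leq R_0}\big(|f(t,\cdot)|\big)_{B_R(x)},\qquad g=|b|+MD\sigma .
$$

\begin{definition}
Let $\theta\geq0$. A solution of \eqref{sde} is called $\theta$-{\em tame} if, with probability one, $\int_s^Tg^2(t,x_t)\,dt<\infty$ for all $0<s<T<\infty$ and
$$
\nlimsup_{s\downarrow0}\frac1{|\ln s|}\int_s^1g^2(t,x_t)\,dt\leq\theta .
$$
\end{definition}

Solutions satisfying \eqref{energy} are $0$-tame.

\begin{theorem}\label{main}
There is $\theta_0=\theta_0(d,d_1,\delta)>0$ such that every $\theta_0$-tame solution of \eqref{sde} is strong and any two $\theta_0$-tame solutions are indistinguishable.
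\end{theorem}

\begin{corollary}\label{cor}
(i) Let $\sigma$ be the unit matrix and $b$ any Borel function. There is at most one solution such that $\int_0^T|b(t,x_t)|^2\,dt<\infty$ (a.s.) for all $T$, and it is strong. Such a solution exists if
$$
E\exp\Big(\frac12\int_0^T|b(t,x_0+w_t)|^2\,dt\Big)<\infty\quad\text{for all }T.
$$

(ii) Let $b,D\sigma\in L_2([0,T]\times B_R)$ for all $T,R$. Suppose that on some probability space there is a solution with initial distribution $\nu$ such that $x_t$ has a density bounded on each $[0,T]\times B_R$. Then for $\nu$-almost every $x_0$ equation \eqref{sde} has a unique solution satisfying \eqref{energy}, and it is strong.

(iii) If $\sigma$ is the unit matrix, $\Div b=0$, and $b\in L_2([0,T]\times\bR^d)$ for all $T$, then the conclusion of (ii) holds for Lebesgue almost every $x_0$.
\end{corollary}

The next assumption produces a tame solution for every $x_0$. Fix $p\in(2,\infty)$.

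\begin{assumption}[$\varepsilon$]\label{ass2}
We have $|b|+|D\sigma|\leq f_1+f_2$, where $f_1,f_2\geq0$ are Borel functions on $\bR^{d+1}$ with the following properties. For a locally integrable $\lambda(t)\geq0$, almost all $t$, and all $u\in C_0^\infty(\bR^d)$,
\begin{equation}\label{fb}
\int f_1^2(t,x)u^2\,dx\leq\varepsilon^2\int|Du|^2\,dx+\lambda(t)\int u^2\,dx .
\end{equation}
For all $t,x$ and $R\leq R_0$,
\begin{equation}\label{morrey}
(f_2^p)_{C_R(t,x)}\leq(\varepsilon/R)^p .
\end{equation}
\end{assumption}

\begin{theorem}\label{exist}
There is $\varepsilon=\varepsilon(d,d_1,\delta,p)>0$ such that under Assumption \ref{ass2} $(\varepsilon)$, for every $x_0$, equation \eqref{sde} has a unique $\theta_0$-tame solution, and it is strong.
\end{theorem}

To state the last theorem, identify $\bR^2$ with $\mathbb C$ and $w_t$ with $w^1_t+iw^2_t$. Put $\kappa(x)=1/\ln(1/|x|)$ for $0<|x|<1$ and $\kappa(0)=0$. Take $\zeta\in C_0^\infty(B_{e^{-6}})$ such that $0\leq\zeta\leq1$ and $\zeta=1$ near the origin. Consider the equations
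\begin{align}
dx_t&=dw_t+\alpha(x_t)\,d\bar w_t,&\alpha(x)&=3\zeta(x)\kappa(x)\,x/\bar x,\label{exA}\\
dx_t&=dw_t+b(x_t)\,dt,& b(x)&=(-5+6i)\zeta(x)\kappa(x)/\bar x,\label{exB}
\end{align}
where $\alpha(0)=b(0)=0$. In \eqref{exA} the matrix $\sigma$ is symmetric and continuous, with eigenvalues $1\pm3\zeta\kappa\in[1/2,3/2]$. In both cases $f=|b|+|D\sigma|$ has compact support and $f\leq N\kappa(x)/|x|$. Hence
\begin{equation}\label{llogl}
\int_{\bR^2}f^2\ln^\beta(e+f)\,dx<\infty
\end{equation}
for every $\beta<1$. In particular, $D\sigma,b\in L_2$.

\begin{theorem}\label{plane}
For every $x_0\in\bR^2$ each of the equations \eqref{exA} and \eqref{exB} has a solution on some probability space but has no strong solution. Pathwise uniqueness fails for both.
\end{theorem}

\begin{remark}
If $d\geq3$ and $D\sigma,b\in L_d$, then \eqref{fb} holds for $|b|+|D\sigma|$ with any $\varepsilon>0$ by Sobolev's inequality. In that case solutions are weakly unique (\cite{Kr_ell}), so all of them are tame. Thus Theorem \ref{exist} contains the main theorem of \cite{Kr_W}, including its unconditional uniqueness. For $f_2=0$ and $d_1=d$ the strong existence in Theorem \ref{exist} is proved in \cite{LZ}, with uniqueness in a different class. Conditions of type \eqref{morrey} come from Krylov's work (see \cite{Kr_book}, \cite{Kr_A}). The point of Theorem \ref{exist} is that both classes, and their sum, fall under Theorem \ref{main}.
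\end{remark}

\begin{remark}
If $d=2$ and \eqref{llogl} holds with $\beta=1$, then Trudinger's inequality on unit balls, applied to $fI_{f>n}$, gives \eqref{fb} with any $\varepsilon>0$. So in the plane $\beta=1$ is the exact threshold for strong solvability.

Adding $d-2$ independent Wiener coordinates to \eqref{exA} or \eqref{exB} gives equations in $\bR^d$ without strong solutions for which $R^2(f^2)_{B_R(x)}\to0$ as $R\downarrow0$ uniformly in $x$. Hence $p=2$ cannot be allowed in \eqref{morrey} for any $d\geq2$. For $d=3$ this also disproves the conjecture in Section 2 of \cite{Kr_M} that any Morrey exponent greater than $d/2$ suffices for unit $\sigma$. To have a compactly supported drift there, multiply it by a cut-off function of $x^3$ equal to one on $[-1,1]$. Freezing a path of $w^3$ that stays in $(-1,1)$ up to time $2$ turns a strong solution from the origin into a strong solution of \eqref{exB} from the origin on $[0,2]$, and Section \ref{sec plane} excludes this.
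\end{remark}

\begin{remark}
Theorem \ref{main} is false with an arbitrary finite $\theta$ in place of $\theta_0$. Indeed, the drift without strong solutions in \cite{LZ} satisfies $|b|\leq Nt^{-1/2}$. The same example shows that the exponent $2$ in \eqref{energy} cannot be lowered.

Uniqueness cannot be extended to all solutions either. For $d=1$, $\sigma=1$, $x_0=0$, and $b=t^{-3/4}I_{x>t^{1/4}}$, there is a solution equal to $w_t$ for small $t$, which satisfies \eqref{energy}, and another one equal to $w_t+4t^{1/4}$ for small $t$.

We do not know the best value of $\theta_0$, nor whether $MD\sigma$ can be replaced with $|D\sigma|$ in the definition of $g$.
\end{remark}

Section \ref{sec two} contains the two-point estimate. In Section \ref{sec appr} we approximate a given solution by solutions of equations with smooth coefficients. Theorems \ref{main}, \ref{exist}, and \ref{plane} are proved in Sections \ref{sec main}, \ref{sec exist}, and \ref{sec plane}. By parabolic scaling we assume from now on that $R_0=1$.

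\mysection{A two-point estimate in the case of smooth coefficients}\label{sec two}

In this section $(\sigma,b)$ and $(\tilde\sigma,\tilde b)$ are two pairs of coefficients satisfying Assumption \ref{ass1}. They are bounded and infinitely differentiable in $x$ with bounded derivatives. We drop the argument $t$. Constants $N$ depend only on $d,d_1,\delta$, and $\|\cdot\|$ is the $L_2$-norm over $\bR^d$ or $\bR^{2d}$.

Fix $\eta>0$ and for $x,y\in\bR^d$ set
$$
r=(\eta^2+|x-y|^2)^{1/2},\qquad\Gamma=(x-y)/r^2,
$$
\begin{equation}\label{gamma}
\begin{split}
\gamma^2={}&1+|D\sigma(x)|^2+|D\tilde\sigma(y)|^2+r^{-2}|\sigma(x)-\tilde\sigma(y)|^2\\
&+|b(x)|^2+|\tilde b(x)|^2+|\tilde b(y)|^2+\eta^{-1}|b(x)-\tilde b(x)| .
\end{split}
\end{equation}
Let $x_t$ and $y_t$ solve the equations with coefficients $(\sigma,b)$ and $(\tilde\sigma,\tilde b)$ and the same Wiener process. With $V_k=\sigma^{ik}(x)D_{x^i}+\tilde\sigma^{ik}(y)D_{y^i}$, the generator of $(x_t,y_t)$ is
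\begin{equation}\label{gen}
\cL=\tfrac12V_kV_k+c^i(x)D_{x^i}+\tilde c^i(y)D_{y^i},
\end{equation}
where $c^i=b^i-\frac12\sigma^{jk}D_j\sigma^{ik}$ and $\tilde c$ is defined likewise. Note that $c(x)$, $\tilde c(y)$, and the divergences of the fields $V_k$ are bounded by $N\gamma$.

The operator $\cL$ is degenerate, and the energy method controls only $Vh=(V_kh)$. The following lemma shows that this suffices.

\begin{lemma}\label{form}
Let $h\geq0$ be a Schwartz function on $\bR^{2d}$ and $\Lambda=|Vh|+\gamma h$. Then
$$
\Big|\int\cL(h^2)\,dxdy\Big|+\Big|\int\big(\tilde b(x)-\tilde b(y)\big)\cdot\Gamma\,h^2\,dxdy\Big|\leq N\|\gamma h\|\,\|\Lambda\| .
$$
\end{lemma}

Proof. Let $\tau=a^{-1}\sigma$, so that $\tau^{jk}\sigma^{lk}=\delta^{jl}$. Integration by parts in $y$ gives
$$
D_j\int h^2\,dy=\tau^{jk}(x)\int\big(V_k(h^2)+h^2D_i\tilde\sigma^{ik}(y)\big)\,dy .
$$
This and its counterpart with $x$ and $y$ interchanged yield
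\begin{equation}\label{marg}
\Big|D_x\int h^2\,dy\Big|\leq N\int h\Lambda\,dy,\qquad\Big|D_y\int h^2\,dx\Big|\leq N\int h\Lambda\,dx .
\end{equation}
To estimate the first integral in the lemma, integrate the term $V_kV_k(h^2)$ in \eqref{gen} by parts once and apply \eqref{marg} to the other two terms.

Call the second integral $J$. For $\varepsilon>0$ define a smooth $\psi>0$ on $\bR^d$ by
$$
\psi^2(x)=\int\big(h^2(x,y)+h^2(y,x)\big)\,dy+\varepsilon^2e^{-|x|^2},
$$
and put $\beta=\psi\tilde b$ and $\Psi=\psi(x)+\psi(y)$. By \eqref{marg} and the Cauchy inequality
\begin{equation}\label{psi}
\|D\psi\|\leq N\|\Lambda\|+O(\varepsilon),\qquad\|\beta\|\leq\|\gamma h\|+O(\varepsilon).
\end{equation}
For a function $f$ on $\bR^d$ set $f^\sharp=(\bM f(x)+\bM f(y))h/\Psi$. Both marginals of $h^2$ are at most $\psi^2$. Therefore
\begin{equation}\label{sharp}
\|f^\sharp\|\leq2\|\bM f\|\leq N\|f\| .
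\end{equation}
Recall also that for smooth $f$ we have $|Df|\leq\bM Df$ and
\begin{equation}\label{lip}
|f(x)-f(y)|\leq N|x-y|\big(\bM Df(x)+\bM Df(y)\big).
\end{equation}

We substitute into $J$ the identity
\begin{equation}\label{split}
\tilde b(x)-\tilde b(y)=2\,\frac{\beta(x)-\beta(y)}\Psi-\big(\tilde b(x)+\tilde b(y)\big)\frac{\psi(x)-\psi(y)}\Psi .
\end{equation}
By \eqref{lip} the second term contributes at most $N\|\gamma h\|\,\|(D\psi)^\sharp\|$.

To treat the first term, let $H^{ij}$ be the $j$th derivative of the Newtonian potential of $\beta^i$. Then $H$ is smooth and bounded, $D_jH^{ij}=\beta^i$, and $\|DH\|=\|\beta\|$. With $G=H(x)-H(y)$ we have
$$
\beta^i(x)-\beta^i(y)=\tau^{jk}(x)V_kG^{ij}-\tau^{jk}(x)\big(\sigma^{lk}(x)-\tilde\sigma^{lk}(y)\big)D_lH^{ij}(y).
$$
The last term contributes at most $N\|\gamma h\|\,\|(DH)^\sharp\|$. In the term with $V_kG^{ij}$ we integrate by parts. There is no contribution from infinity, since $h^2/\Psi$ is integrable. Let $V_k^*$ be the formal adjoint of $V_k$. Since $|\Gamma|\leq1/r$ and $|V_k\Gamma|\leq N\gamma/r$,
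$$
\big|V_k^*\big(\tau^{jk}\Gamma^ih^2/\Psi\big)\big|\leq\frac{Nh}{r\Psi}\big(\Lambda+(D\psi)^\sharp\big).
$$
By \eqref{lip} we have $|G|h/(r\Psi)\leq N(DH)^\sharp$. Altogether, using \eqref{sharp},
$$
|J|\leq N\|\gamma h\|\,\|D\psi\|+N\|\beta\|\big(\|\Lambda\|+\|D\psi\|\big).
$$
It remains to use \eqref{psi} and let $\varepsilon\downarrow0$. The lemma is proved.

\begin{theorem}\label{two}
Let $q=4d+4$. There is $K=K(d,d_1,\delta)$ such that, for any $T>0$ and nonnegative $\varphi\in C_0^\infty(\bR^{2d})$, the function
$$
v(t,x,y)=E\Big[\varphi(x_T,y_T)\exp\Big(-K\int_t^T\gamma^2(s,x_s,y_s)\,ds\Big)\,\Big|\,x_t=x,\ y_t=y\Big]
$$
satisfies $\|v(t,\cdot)/r\|_{L_q(\bR^{2d})}\leq\|\varphi/r\|_{L_q(\bR^{2d})}$ for all $t\in[0,T]$.
\end{theorem}

Proof. The function $\gamma^2\geq1$ is bounded and Lipschitz in $(x,y)$ uniformly in $t$. Mollifying $\gamma^2-1/4$ gives a function $\gamma_1$ with bounded derivatives in $(x,y)$ such that $\gamma^2/2\leq\gamma_1\leq\gamma^2$. We replace $\gamma^2$ with $\gamma_1$ in the definition of $v$, which only increases $v$. We may also assume that all data are piecewise constant in $t$. Indeed, substituting suitable step functions for $t$ preserves the hypotheses and approximates the data in measure, and the estimate passes to the limit by Fatou's lemma.

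Now $v(t,\cdot)$ is a Schwartz function and $\partial_tv+\cL v=K\gamma_1v$. Set $u=v/r$ and $h=u^{q/2}$. We have
$$
r^{-1}\cL v=\cL u+r^{-1}V_kr\,V_ku+r^{-1}u\cL r,\qquad qu^{q-1}\cL u\leq\cL(h^2)-|Vh|^2 .
$$
Furthermore, $|Vr|\leq\gamma r$ and
$$
\frac{\cL r}r\leq\big(b(x)-\tilde b(y)\big)\cdot\Gamma+\frac{|\sigma(x)-\tilde\sigma(y)|^2}{2r^2}\leq\big(\tilde b(x)-\tilde b(y)\big)\cdot\Gamma+\gamma^2 .
$$
Multiply the equation by $qu^{q-1}/r$, integrate, and use Lemma \ref{form}. This gives
$$
-\frac d{dt}\|h\|^2\leq-\|Vh\|^2+N\|\gamma h\|\big(\|Vh\|+\|\gamma h\|\big)-\frac{qK}2\|\gamma h\|^2 .
$$
The right-hand side is nonpositive if $K$ is large enough. Since $h^2=u^q$, the theorem is proved.

\mysection{Approximating a given solution}\label{sec appr}

We return to the general coefficients. We will use the following estimate of Krylov \cite{Kr_86}. Let $dx_t=\sigma_t\,dw_t+b_t\,dt$, where the eigenvalues of $\sigma_t\sigma_t^*$ lie in $[\delta,\delta^{-1}]$. Let $\tau$ be a stopping time with values in $[s,s+S]$ and let $B=E\int_s^\tau|b_t|\,dt$. Then for Borel $f\geq0$
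\begin{equation}\label{kr}
E\int_s^\tau f(t,x_t)\,dt\leq N(d,\delta)(S+B^2)^{d/(2d+2)}\|f\|_{L_{d+1}(\bR^{d+1})} .
\end{equation}
In particular, for any solution of \eqref{sde} the process $(t,x_t)$ spends zero time in any set of Lebesgue measure zero.

Take an even nonnegative $\zeta\in C_0^\infty(B_1)$ with unit integral and let $\sigma^{(\varepsilon)}(t,x)=\int\sigma(t,x+\varepsilon\xi)\zeta(\xi)\,d\xi$. This matrix may degenerate, so we add $d$ columns to it. Take a smooth function $\chi$ of $d\times d_1$ matrices $m$, with values in $[0,1]$ and bounded derivatives. We require that $\chi(m)=0$ if the eigenvalues of $mm^*$ lie in $[\delta,\delta^{-1}]$ and $\chi(m)=1$ if one of them is at most $\delta/2$. For $0<\varepsilon\leq1/4$ define
$$
\sigma_\varepsilon=\big(\sigma^{(\varepsilon)},\chi(\sigma^{(\varepsilon)})I\big),\quad\sigma_0=(\sigma,0),\quad g_\varepsilon(t,x)=1+\sup_{\varepsilon\leq R\leq1/2}\big(|D\sigma(t,\cdot)|\big)_{B_R(x)} .
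$$
Then $\sigma_\varepsilon$ has bounded derivatives in $x$ of all orders and satisfies Assumption \ref{ass1} with $\delta/2$ in place of $\delta$.

\begin{lemma}\label{moll}
With $N=N(d,d_1,\delta)$ the following holds.

(i) We have $|D\sigma_\varepsilon|\leq Ng_\varepsilon$. If $\varepsilon,\varepsilon'\leq\eta$ and $r=(\eta^2+|x-y|^2)^{1/2}$, then
$$
|\sigma_\varepsilon(t,x)-\sigma_{\varepsilon'}(t,y)|\leq Nr\big(g_\varepsilon(t,x)+g_{\varepsilon'}(t,y)\big).
$$

(ii) If $|x-y|\leq\varepsilon$, then $g_\varepsilon(t,y)\leq N(1+g(t,x))$.

(iii) For almost all $(t,x)$ we have $|\sigma_\varepsilon-\sigma_0|\leq N\varepsilon g$ and $|\sigma_\varepsilon-\sigma_0|=o(\varepsilon)$ as $\varepsilon\downarrow0$.
\end{lemma}

Proof. Since $\chi$ is Lipschitz and $\chi(\sigma)=0$, it suffices to consider $\sigma^{(\varepsilon)}$. Both $D\sigma^{(R)}(x)$ and
$$
\partial_R\sigma^{(R)}(x)=\int\xi^jD_j\sigma(x+R\xi)\zeta(\xi)\,d\xi
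$$
are bounded by $N(|D\sigma|)_{B_R(x)}$. As $\zeta$ is even, $\partial_R\sigma^{(R)}(x)\to0$ as $R\downarrow0$ at Lebesgue points of $D\sigma$. This proves (iii) and the first part of (i).

The second part of (i) is trivial for $r>1/4$. For $r\leq1/4$ the above bounds give
$$
|\sigma^{(\varepsilon)}(x)-\sigma^{(r)}(x)|+|\sigma^{(r)}(x)-\sigma^{(r)}(y)|\leq Nrg_\varepsilon(x)
$$
and $|\sigma^{(r)}(y)-\sigma^{(\varepsilon')}(y)|\leq Nrg_{\varepsilon'}(y)$. Finally, (ii) follows from $B_R(y)\subset B_{2R}(x)$ for $R\geq\varepsilon$. The lemma is proved.

Let $x_t$ be a solution of \eqref{sde}. Passing to a product space, we assume that there is a $d$-dimensional Wiener process $w'$ independent of $(x_\cdot,w_\cdot)$ such that $\hat w=(w,w')$ is a Wiener process with respect to $\{\cF_t\}$. Then $dx_t=\sigma_0\,d\hat w_t+b\,dt$.

\begin{lemma}\label{appr}
Let $0<t_0<T$ and $\int_{t_0}^Tg^2(t,x_t)\,dt<\infty$ (a.s.). Then there exist numbers $\varepsilon_n\to0$, functions $b_n\in C_0^\infty(\bR^{d+1})$, probability measures $P_n$ equivalent to $P$, and processes $w^n_t=\hat w_t+\int_0^t\vartheta^n_s\,ds$ with the following properties.

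(i) $P_n=P$ on $\cF_{t_0}$ and $P_n\to P$ in variation. The process $w^n$ is an $\{\cF_t\}$-Wiener process under $P_n$, and $\int_0^T|\vartheta^n_t|^2\,dt\to0$ uniformly on $\Omega$.

(ii) Let $y^n$ be the solution on $[t_0,T]$ of
\begin{equation}\label{yn}
dy^n_t=\sigma_{\varepsilon_n}(t,y^n_t)\,dw^n_t+b_n(t,y^n_t)\,dt,\qquad y^n_{t_0}=x_{t_0}.
\end{equation}
Then $P(\sup_{[t_0,T]}|y^n_t-x_t|\geq\varepsilon_n)\to0$ and, in probability,
$$
\int_{t_0}^T\big(|b_n(t,x_t)-b(t,x_t)|^2+|b_n(t,y^n_t)-b(t,x_t)|^2\big)\,dt\to0 .
$$
\end{lemma}

Proof. The function $b$ is square integrable with respect to the finite measure
$$
\Gamma\mapsto E\exp\Big(-\int_{t_0}^T|b(t,x_t)|^2\,dt\Big)\int_{t_0}^TI_\Gamma(t,x_t)\,dt .
$$
Take $b_n\in C_0^\infty$ converging to $b$ in $L_2$ of this measure. Then $Z^n_t:=\int_{t_0}^t|b-b_n|^2(s,x_s)\,ds$ satisfies $P(Z^n_T\geq\alpha_n)\to0$ for some $\alpha_n\downarrow0$. Put
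$$
\tau_n=T\wedge\inf\{t\geq t_0:Z^n_t\geq\alpha_n\},\qquad\vartheta^n_t=I_{t_0<t\leq\tau_n}\big(\sigma_0^*a^{-1}(b-b_n)\big)(t,x_t).
$$
We have $\int|\vartheta^n|^2\,dt\leq\alpha_n/\delta$, and Girsanov's theorem provides $P_n$ satisfying (i). On $[t_0,\tau_n]$ we have $dx_t=\sigma_0(t,x_t)\,dw^n_t+b_n(t,x_t)\,dt$.

Fix $n$ and $R$. Let $y$ solve \eqref{yn} with $\varepsilon$ in place of $\varepsilon_n$, and let $z=y-x$. Let $\tau$ be the minimum of $\tau_n$, the first time $|z_t|=\varepsilon$, and the first time $A_t:=\int_{t_0}^t(1+g^2(s,x_s))\,ds$ reaches $R$. By Lemma \ref{moll} (i), (ii), for $t\leq\tau$
$$
|\sigma_\varepsilon(t,y_t)-\sigma_0(t,x_t)|\leq N(1+g(t,x_t))|z_t|+|\sigma_\varepsilon-\sigma_0|(t,x_t).
$$
Apply It\^o's formula to $e^{-N'A_t}|z_t|^2$, where $N'$ is large and depends on $b_n$ but not on $\varepsilon$. With $E_n$ the expectation under $P_n$, we get
$$
e^{-N'R}E_n|z_\tau|^2\leq2E_n\int_{t_0}^\tau|\sigma_\varepsilon-\sigma_0|^2(t,x_t)\,dt .
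$$
The right-hand side is $o(\varepsilon^2)$ by Lemma \ref{moll} (iii) and dominated convergence. Hence $P_n(|z_\tau|=\varepsilon)\to0$. Since $R$ is arbitrary and $P_n$ is equivalent to $P$, it follows that $P(\sup_{[t_0,\tau_n]}|z_t|\geq\varepsilon)\to0$ as $\varepsilon\downarrow0$.

Choose $\varepsilon_n\leq1/(4n)$ so that this probability and $\varepsilon_n\sup|Db_n|$ are less than $1/n$. Then (ii) holds, and the lemma is proved.

\mysection{Proof of Theorem \protect\ref{main}}\label{sec main}

Let $x_t$ be a $\theta_0$-tame solution, where $\theta_0<1/2$ will be chosen below, and fix $T>0$. We enlarge the probability space once more and include in $\cF_0$ a copy $x'_\cdot$ of $x_\cdot$ independent of $(x_\cdot,\hat w_\cdot)$. We will show that $x_T$ is well approximated by solutions of smooth equations started from $x'_{t_0}$ at a small time $t_0$.

{\em Step 1: the choice of $t_0$.} Take a small $s>0$ and put $\eta=s^{3/8}$. Let $\tau$ be the minimum of $2s$ and the first time at which $\int_s^t|b(u,x_u)|^2\,du$ reaches $|\ln s|$. Then \eqref{kr} applies with $S=s$ and $B^2\leq s|\ln s|$. By duality the measure $P(t<\tau,x_t\in dx)\,dt$ on $(s,2s)\times\bR^d$ has a density $\rho$ with $\int\rho^{1+1/d}\,dxdt\leq N(s|\ln s|)^{1/2}$. Hence there is $t_0\in(s,2s)$ such that $\rho(t_0,\cdot)$ is the density of $P(t_0<\tau,x_{t_0}\in dx)$ and
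$$
\int\rho^{1+1/d}(t_0,x)\,dx\leq N(|\ln s|/s)^{1/2}.
$$
Let $G\in\cF_{t_0}$ be the event that $\tau>t_0$, $|x_{t_0}-x_0|\leq\eta$, and the same two conditions hold for $x'$. Since $(|\ln s|/s)^{d/(d+1)}\leq N/s$, H\"older's inequality shows that for $u\geq0$ and $q=4d+4$
\begin{equation}\label{start}
EI_Gu(x_{t_0},x'_{t_0})\leq\big(EI_Gu^4(x_{t_0},x'_{t_0})\big)^{1/4}\leq Ns^{-1/4}\|u\|_{L_q(\bR^{2d})} .
\end{equation}

Set $A=\int_{t_0}^T(1+g^2(t,x_t))\,dt$. We claim that
\begin{equation}\label{pi}
\pi(s):=P(G^c)+2P(A>2\theta_0|\ln s|)\to0\quad\text{as }s\downarrow0 .
\end{equation}
For the second term and for $P(\tau\leq t_0)$ this follows directly from tameness. Also, with probability one,
$$
\int_0^{2s}|b(t,x_t)|\,dt\leq\sum_{j\geq0}\Big(2^{-j}s\int_{2^{-j}s}^1g^2(t,x_t)\,dt\Big)^{1/2}=O\big((s|\ln s|)^{1/2}\big),
$$
and the stochastic integral in \eqref{sde} at time $t_0$ has second moment $O(s)$. So $P(|x_{t_0}-x_0|>\eta)\to0$, and \eqref{pi} follows.

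{\em Step 2: the two-point motion.} Apply Lemma \ref{appr} on $[t_0,T]$. Let $\tilde y^{n,m}$ be the solution of \eqref{yn} with $w^m$ in place of $w^n$ and with initial value $x'_{t_0}$. Define $\tilde y^n$ in the same way with $\hat w$ in place of $w^m$. For fixed $n$ the coefficients are Lipschitz, so $\tilde y^{n,m}_T\to\tilde y^n_T$ in probability as $m\to\infty$. Observe that the $P_m$-law of $\tilde y^{n,m}$, the $P$-law of $\tilde y^n$, and the $P_n$-law of $y^n$ coincide.

Under $P_m$ the pair $(y^m,\tilde y^{n,m})$ is the process of Section \ref{sec two} with coefficients $(\sigma_{\varepsilon_m},b_m)$ and $(\sigma_{\varepsilon_n},b_n)$. Let $\gamma$ and $K$ correspond to these coefficients and to our $\eta$. Set
$$
F_{m,n}=g^2_{\varepsilon_m}+|b_m|^2+|b_n|^2+\eta^{-1}|b_m-b_n| .
$$
If $\varepsilon_m,\varepsilon_n\leq\eta$, then \eqref{gamma} and Lemma \ref{moll} (i) give
$$
\gamma^2(t,x,y)\leq NF_{m,n}(t,x)+NF_{n,n}(t,y).
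$$
By Lemmas \ref{moll} (ii) and \ref{appr} (ii), there is $N_1=N_1(d,d_1,\delta)$ such that
$$
\lim_{n\to\infty}\nlimsup_{m\to\infty}P\Big(\int_{t_0}^T\big(F_{m,n}(t,y^m_t)+F_{n,n}(t,y^n_t)\big)\,dt>N_1A\Big)=0 .
$$
Now use the equality of laws just observed and the convergence $P_n\to P$ in variation. We obtain $N_2=N_2(d,d_1,\delta)$ such that
\begin{multline}\label{kill}
\nlimsup_{n\to\infty}\nlimsup_{m\to\infty}P_m\Big(\int_{t_0}^T\gamma^2(t,y^m_t,\tilde y^{n,m}_t)\,dt>N_2\theta_0|\ln s|\Big)\\
\leq2P(A>2\theta_0|\ln s|).
\end{multline}
We fix $\theta_0\in(0,1/2)$ so that $KN_2\theta_0\leq1/16$.

Let $\ell(x,y)=|x-y|^2/(1+|x-y|^2)$. Take $\zeta_R\in C_0^\infty(\bR^d)$ with $I_{B_R}\leq\zeta_R\leq1$, and apply Theorem \ref{two} to $\varphi=\zeta_R(x)\zeta_R(y)\ell(x,y)$. Since $\ell\leq r$, the norm $\|\varphi/r\|_{L_q}$ is bounded by a constant $N_R$ independent of $s$. On $G$ we have $r(x_{t_0},x'_{t_0})\leq3\eta$. Therefore \eqref{start} with $u=v(t_0,\cdot)/r$ gives
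$$
EI_Gv(t_0,x_{t_0},x'_{t_0})\leq N_Rs^{3/8-1/4}=N_Rs^{1/8}.
$$
Outside the event in \eqref{kill} the exponential in the definition of $v$ is at least $s^{1/16}$. Since $\varphi\leq1$ and $P_m=P$ on $\cF_{t_0}$, we conclude that
$$
\nlimsup_{n\to\infty}E\varphi(x_T,\tilde y^n_T)=\nlimsup_{n\to\infty}\lim_{m\to\infty}E_m\varphi(y^m_T,\tilde y^{n,m}_T)\leq N_Rs^{1/16}+\pi(s).
$$

{\em Step 3: conclusion.} The law of $\tilde y^n_T$ converges weakly to that of $x_T$. Hence
$$
\nlimsup_{n\to\infty}E\ell(x_T,\tilde y^n_T)\leq2P(|x_T|\geq R)+N_Rs^{1/16}+\pi(s).
$$
Choosing $R$, then $s$, and then $n$, we can make $E\ell(x_T,\tilde y^n_T)$ as small as we wish. The variable $\tilde y^n_T$ is a Borel function of $w|_{[0,T]}$ and of the pair $(w',x')$, which is independent of $(x,w)$. By Fubini's theorem we can freeze $(w',x')$ without increasing the expectation. Thus $x_T$ is a limit in probability of $\cF^w_T$-measurable variables, and the solution is strong.

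Now let $x$ and $y$ be two $\theta_0$-tame solutions. Add to $\cF_0$ a fair coin independent of $(x,y,w)$, and let $z$ equal $x$ or $y$ according to the coin. Then $z$ is a $\theta_0$-tame solution, so $z_t=\Phi_t(w)$ (a.s.) for a Borel function $\Phi_t$. By the independence of the coin, $x_t=\Phi_t(w)=y_t$ (a.s.). The theorem is proved.

\medskip
{\em Proof of Corollary \ref{cor}.} A strong solution is a function of the Wiener path, so it can be transferred to any probability space together with property \eqref{energy}. It therefore suffices to find a solution satisfying \eqref{energy} on some space. In (i) it is given by Novikov's and Girsanov's theorems.

In (ii) we have $g\in L_2([0,T]\times B_R)$ by the maximal inequality. Hence $E\int_0^Tg^2(t,x_t)I_{|x_t|<R}\,dt<\infty$ for all $R$, which implies \eqref{energy}. It remains to condition on the initial point.

In (iii) let $b_n$ be mollifications of $b$, and start the corresponding solutions $x^n$ from the standard Gaussian law. Their flows preserve Lebesgue measure, so the densities of $x^n_t$ are at most one and $E\int_0^T|b_n(t,x^n_t)|^2\,dt$ is bounded. Hence the laws of $(x^n,w)$ are tight. Any limit has densities at most one. Approximating $b$ in $L_2$ by continuous functions with compact support shows that the limit solves the equation. Now (ii) applies, and the corollary is proved.

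\mysection{Proof of Theorem \protect\ref{exist}}\label{sec exist}

Suppose that Assumption \ref{ass2} $(\varepsilon)$ holds with $\varepsilon\leq1$, and let $0<s\leq1$ and $T\geq2$. Constants $N$ depend only on $d,d_1,\delta,p$. Constants $N_T$ may also depend on $T$, $\lambda$, and $\varepsilon$.

\begin{lemma}\label{fp}
Let $S=(s,T)\times\bR^d$ and let $\rho(t,\cdot)$ be probability densities. Suppose that $D\rho,J\in L_1(S)$ and $\partial_t\rho+\Div J=0$ in $S$. Then
$$
\int_Sg^2\rho\,dxdt\leq N\varepsilon^2\int_S\frac{|D\rho|^2+|J|^2}\rho\,dxdt+N_T .
$$
\end{lemma}

Proof. It suffices to prove the estimate for $f_i+Mf_i$, $i=1,2$, in place of $g$.

First we show that $Mf_1$ inherits \eqref{fb} (cf.\ \cite{MV}). Fix $t$ and let $B=B_R(x)$. Testing \eqref{fb} with a cut-off function gives $(f_1^2)_B\leq N(\varepsilon^2R^{-2}+\lambda)$. If $\lambda R^2\geq\varepsilon^2$, then $(f_1)_B\leq N\sqrt\lambda$. Otherwise, by the Sobolev--Poincar\'e inequality with an exponent $m=m(d)\in(1,2)$,
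\begin{align*}
|u(x)|(f_1)_B&\leq(f_1|u|)_B+N\varepsilon R^{-1}\big(|u-u(x)|^2\big)_B^{1/2}\\
&\leq\bM(f_1u)(x)+N\varepsilon\big(\bM|Du|^m(x)\big)^{1/m}.
\end{align*}
By the maximal inequality, $f_1+Mf_1$ satisfies \eqref{fb} with $N\varepsilon^2$ and $N\lambda$. Taking $u=\sqrt{\rho(t,\cdot)}$ settles the case $i=1$.

Next let $f=f_2+Mf_2$ and $R\leq1$. For $x\in B_R(y)$
$$
Mf_2(t,x)\leq\bM\big(f_2(t,\cdot)I_{B_{2R}(y)}\big)(x)+N\max_{j\geq0:\,2^jR\leq4}\big(f_2(t,\cdot)\big)_{B_{2^jR}(y)} .
$$
By \eqref{morrey}, the integral of the $p$th power of the $j$th average over a time interval of length $2R^2$ is at most $N\varepsilon^p(2^jR)^{2-p}$. As $p>2$, we can sum over $j$. So $f$ satisfies \eqref{morrey} with $N\varepsilon$ in place of $\varepsilon$.

The rest follows the method of \cite{CF}. Write $z=(t,x)$ and let $F^p(z)=\sup_{R>0}(f^p\wedge n)_{C_R(z)}$. For almost all $z$ and all $R\leq1$,
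\begin{equation}\label{a1}
(F^2)_{C_R(z)}\leq N\min\big(F^2(z),\varepsilon^2R^{-2}\big).
\end{equation}
The first bound is the Coifman--Rochberg theorem \cite{CR}, which says that a power less than one of a maximal function is an $A_1$ weight. For the second, the part of $f$ outside $C_{2R}(z)$ contributes at most $N\varepsilon/R$ to $F$ on $C_R(z)$. The part inside is handled by the weak $(1,1)$ inequality, since $2/p<1$.

Let $\Phi=(|D\rho|+|J|)I_S$. Take a smooth probability density $\zeta$ supported in $(0,1/2)\times B_1$ and set
$$
\rho_R(t,x)=\int\rho(t\pm R^2\tau,x+R\xi)\zeta(\tau,\xi)\,d\tau d\xi,\qquad R\leq1,
$$
where the sign is chosen so that $t\pm1/2\in[s,T]$. Differentiate in $R$, replace $\partial_t\rho$ with $-\Div J$, and integrate that term by parts in $\xi$. We find $|\partial_R\rho_R(z)|\leq N(\Phi)_{C_R(z)}$. Hence almost everywhere in $S$
$$
\rho(z)\leq N\int_0^1(\Phi)_{C_R(z)}\,dR+N(\rho I_S)_{C_1(z)} .
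$$
Multiply by $F^2$, integrate, and use Fubini's theorem. By \eqref{a1} we have $\int_0^1(F^2)_{C_R(z)}\,dR\leq N\varepsilon F(z)$, so
$$
\int_SF^2\rho\leq N\varepsilon\int_SF\Phi+NT\leq\frac12\int_SF^2\rho+N\varepsilon^2\int_S\frac{\Phi^2}\rho+NT .
$$
Since $F$ is bounded and $F^p\geq f^p\wedge n$ (a.e.), it remains to let $n\to\infty$. The lemma is proved.

For $n\geq4$ let $x^n$ be the solution, starting from $x_0$ and driven by $\hat w$, of the equation with coefficients $\sigma_{1/n}$ and $b_n=bI_{|b|\leq n}$. It exists and is strong by Girsanov's theorem and Theorem \ref{main}. The next proof uses Nash's entropy method.

\begin{lemma}\label{expo}
If $\varepsilon=\varepsilon(d,d_1,\delta,p)$ is small enough, then for a constant $N_0=N_0(d,d_1,\delta,p)$ and all $n$ and $s$
\begin{equation}\label{exp}
E\exp\Big(\frac1{2N_0\varepsilon^2}\int_s^Tg^2(t,x^n_t)\,dt\Big)\leq N_Ts^{-1/2}.
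\end{equation}
\end{lemma}

Proof. Take a bounded progressively measurable process $u_t$ and let $y_t$ solve the same equation as $x^n_t$ with $d\hat w_t+u_t\,dt$ in place of $d\hat w_t$. Put
$$
U=E\int_0^T|u_t|^2\,dt,\qquad e(s)=E\int_s^Tg^2(t,y_t)\,dt,\qquad m=E|y_T-x_0| .
$$
The Bou\'e--Dupuis formula (see Chapter 8 of \cite{BD}) states that for bounded Borel functionals $\Phi$
$$
\ln Ee^{\Phi(\hat w)}=\sup_u\Big[E\Phi\Big(\hat w+\int_0^\cdot u_t\,dt\Big)-\frac U2\Big],
$$
where the supremum is over such $u$. By this formula and a truncation of $g$, it suffices to prove that
\begin{equation}\label{goal}
e(s)\leq N_0\varepsilon^2(|\ln s|+U)+N_T .
\end{equation}

Let $a_n=\sigma_{1/n}\sigma_{1/n}^*$ and $\bar u(t,x)=E(u_t\mid y_t=x)$. The law of $y_t$ satisfies $\partial_t\rho+\Div J=0$, where
$$
J=-\tfrac12a_nD\rho+c\rho,\qquad c^i=b^i_n+(\sigma_{1/n}\bar u)^i-\tfrac12D_ja_n^{ij}.
$$
Here $a_n$ is Lipschitz in $x$, $c$ is bounded, and $|c|\leq N(1+g+|\bar u|)$ by Lemma \ref{moll}. For such equations $\rho$ is a density with two-sided Gaussian bounds, and the quantities
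$$
H(t)=\int\rho\ln\rho\,dx,\qquad I(s)=\int_s^Ti(t)\,dt,\quad\text{where }\ i(t)=\int\frac{|D\rho|^2}\rho\,dx,
$$
are finite and satisfy $H(T)-H(s)=\int_SJ\cdot D\rho/\rho$ (see \cite{Ar} and Section 7.4 of \cite{BKRS}). We use these facts only qualitatively.

Lemma \ref{fp} shows that $e(s)$ is finite and that $e(s)\leq N\varepsilon^2(I(s)+e(s)+U)+N_T$. The identity for $H$ gives $(\delta/8)I(s)\leq H(s)-H(T)+N(e(s)+U+T)$. Thus, for small $\varepsilon$,
\begin{equation}\label{eI}
e(s)\leq N\varepsilon^2(I(s)+U)+N_T,\qquad\frac\delta{16}I(s)\leq H(s)-H(T)+NU+N_T .
\end{equation}
The logarithmic Sobolev inequality gives $H(s)\leq(d/2)\ln i(s)$. Comparison with the density proportional to $e^{-|x-x_0|}$ gives $-H(T)\leq m+N$. Therefore, for almost all $s\leq1$,
$$
I(s)\leq N_1\ln(-I'(s))+C,\qquad N_1=8d/\delta,\quad C=N(U+m)+N_T .
$$
This means that the derivative of $\exp((C-I(s))/N_1)$ is at least $1/N_1$. Hence $I(s)\leq C+N_1\ln(N_1/s)$, and by \eqref{eI}
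\begin{equation}\label{em}
e(s)\leq N\varepsilon^2(|\ln s|+U+m)+N_T .
\end{equation}
Finally, by the equation for $y_t$ and \eqref{em},
$$
m\leq N_T\big(1+\sqrt U+\sqrt{e(1)}\big)+\sum_{j\geq1}\big(2^{-j}e(2^{-j})\big)^{1/2}\leq N_T\big(1+\sqrt U+\sqrt m\big).
$$
So $m\leq U+N_T$, and \eqref{em} yields \eqref{goal}. The lemma is proved.

Now we pass to the limit. By \eqref{exp} and H\"older's inequality on dyadic intervals, $E\int_0^Tg^{3/2}(t,x^n_t)\,dt\leq N_T$. It follows that the laws of $(x^n,\hat w)$ are tight, that the functions $b_n(t,x^n_t)$ are uniformly integrable on $\Omega\times[0,T]$, and that \eqref{kr} holds for $x^n$ on $[0,T]$ with a constant independent of $n$.

By Skorokhod's theorem we may assume that a subsequence converges almost surely, on another probability space, to some $(x,\hat w)$. The limit inherits \eqref{kr}. Approximating a bounded Borel $f$ by continuous functions, we then see that $f(t,x^n_t)\to f(t,x_t)$ in $L_1(\Omega\times[0,T])$. Also $\sigma_{1/n}\to\sigma_0$ (a.e.). As in Section 2.6 of \cite{Kr_77}, it follows that $x_t$ solves \eqref{sde}. Taking $f=g^2\wedge R$ and letting $R\to\infty$, we see that $x_t$ satisfies \eqref{exp}.

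By Chebyshev's inequality,
$$
P\Big(\int_s^1g^2(t,x_t)\,dt>2N_0\varepsilon^2|\ln s|\Big)\leq N_Ts^{1/2}.
$$
The Borel--Cantelli lemma along $s=2^{-j}$ shows that $x_t$ is $2N_0\varepsilon^2$-tame. We take $\varepsilon$ so small that $2N_0\varepsilon^2\leq\theta_0$. By Theorem \ref{main} the solution is strong, so it can be transferred to the original probability space, where it is the only $\theta_0$-tame solution. The theorem is proved.

\mysection{Proof of Theorem \protect\ref{plane}}\label{sec plane}

Weak solutions exist for \eqref{exA} because $\sigma$ is bounded and continuous, and for \eqref{exB} because $b\in L_d$ (see \cite{Kr_Ld}). By the Yamada--Watanabe theorem \cite{YW}, it remains to show that there are no strong solutions. We will see that solutions hit the origin, as in the example of D. Gilbarg and J. Serrin \cite{GS}, and that two solutions near the origin move apart however close they start.

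We work in $B_R$, where $R$ is so small that $\zeta=1$ there. We will decrease $R$ finitely many times. The constants $N$ and $c>0$ are absolute. Let $L$ be the generator of the equation and $\cL$ the generator of a pair of its solutions driven by the same $w$. For $x\ne y$ in $B_R$ write
$$
z=x-y,\qquad s=\ln(1/|x|),\qquad\ell=\ln(1/|z|).
$$
For a function $F(s)$ the expression $|x|^2LF$ equals
$$
\tfrac12(1+3/s)^2F''+6F'/s\quad\text{for \eqref{exA}},\qquad\tfrac12F''+5F'/s\quad\text{for \eqref{exB}} .
$$
Hence in both cases
\begin{equation}\label{rad}
L\kappa^7\leq0,\qquad L|x|^2\geq1\qquad\text{in }B_R\setminus\{0\}.
\end{equation}

\begin{lemma}\label{apart}
For small $R$ the following holds for either equation. Let $x_t,y_t$ be solutions driven by the same $w$ with starting points $x_0\ne y_0$ in $B_R$. Let $\tau$ be the minimum of $1$ and the first time one of them leaves $B_R$. Then
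\begin{equation}\label{ap}
E\kappa^7(x_\tau)\leq2E\kappa(x_\tau-y_\tau)+\kappa^7(x_0)+\kappa(x_0-y_0).
\end{equation}
\end{lemma}

Proof. Take a smooth $\phi$ on $\bR$ such that $t\vee3\leq\phi(t)\leq t\vee4$ and $\phi(t)=3$ for $t\leq2$. Set
$$
\chi(x,y)=\big(\ell-\phi(\ell-s)\big)^{-7}.
$$
Then $\chi=\kappa^7(x)$ if $|x|\geq e^4|z|$, and $\chi=(\ell-3)^{-7}$ if $|x|\leq e^2|z|$. The function $\chi$ is smooth for $z\neq0$, and $\kappa^7(x)\leq\chi\leq\kappa^7(x)+\kappa(z)$. So it suffices to show that $z_t=x_t-y_t$ does not vanish on $[0,\tau]$ and to find $\Phi$ such that $0\leq\Phi\leq2\kappa(z)$ and $(\Phi-\chi)(x_t,y_t)$ is a local submartingale on $[0,\tau]$.

\smallskip
{\em Equation \eqref{exA}.} Here $dz_t=(\alpha(x_t)-\alpha(y_t))\,d\bar w_t$. Thus $z_t$ is a time changed planar Wiener process and never vanishes. Take $\Phi=1/\ell$. Then
$$
\cL\Phi=\ell^{-3}|\alpha(x)-\alpha(y)|^2|z|^{-2}\geq0 .
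$$
If $|x|\geq e^4|z|$, then $\cL\chi\leq0$ by \eqref{rad}. If $|x|\leq e^2|z|$, then
$$
\cL\chi=28(\ell-3)^{-9}|\alpha(x)-\alpha(y)|^2|z|^{-2}\leq\cL\Phi .
$$
In the remaining region $\cL\chi\leq N\ell^{-8}|z|^{-2}$. There $y/x=e^{u+iv}$ with $c\leq|u+iv|\leq1/4$, and
$$
|\alpha(x)-\alpha(y)|^2=9\kappa^2(x)\kappa^2(y)u^2+36\kappa(x)\kappa(y)\sin^2v\geq c\ell^{-4}.
$$
Hence $\cL\Phi\geq c\ell^{-7}|z|^{-2}\geq\cL\chi$ in that region too, which settles this case.

\smallskip
{\em Equation \eqref{exB}.} Put $\mu=-5+6i$. Let $D=D_x+D_y$ and let $\Delta$ be the corresponding Laplacian, so that $\cL=\frac12\Delta+b(x)\cdot D_x+b(y)\cdot D_y$. Set
$$
\rho=(|x|^{1/2}+|y|^{1/2})^2,\quad m=|x|\wedge|y|,\quad k=\kappa(\rho),
$$
$$
U=\Re\Big[\frac\mu z\Big(y\ln\frac{|y|}\rho-x\ln\frac{|x|}\rho\Big)\Big].
$$
The function $U$ is bounded and homogeneous of degree zero. Away from the origin $\ln|x|$ is harmonic and $\frac12\Delta(x\ln|x|)=1/\bar x$. Hence for $m>0$
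\begin{equation}\label{lap}
\Lambda:=\tfrac12\Delta\ln\rho=\frac{|z|^2}{4\rho|xy|^{3/2}},\qquad\tfrac12\Delta U=-\Re\Big[\frac\mu z\Big(\frac1{\bar x}-\frac1{\bar y}\Big)\Big]-5\Lambda .
\end{equation}
Also
\begin{equation}\label{k}
\begin{gathered}
Dk=k^2D\ln\rho,\qquad\tfrac12\Delta k=k^2\Lambda+k^3|D\ln\rho|^2,\\
\tfrac12\Delta\ln k=k\Lambda+\tfrac12k^2|D\ln\rho|^2 .
\end{gathered}
\end{equation}
Write $z/x=\xi=\nu e^{-i\omega}$ with $\nu>0$. Let $Q$ be a trigonometric polynomial $Q_0(\omega)$, chosen below, multiplied by a smooth function of $\nu$ equal to $1$ for $\nu\leq1/4$ and to $0$ for $\nu\geq1/2$. We correct $\ln|z|$ in the manner of Zvonkin's transformation and define
$$
\Theta=\ln|z|+kU+6\ln k+k^2Q .
$$
We claim that, for a suitable $Q_0$ and small $R$,
\begin{equation}\label{theta}
\cL\Theta\geq ck^2/(\rho m)\quad\text{if }m>0 .
\end{equation}

First let $\nu\geq1/4$. Then $|z|\geq c\rho$ and $\Lambda\geq c\rho^{-1/2}m^{-3/2}\geq c/(\rho m)$. Since $0\leq k-\kappa(x)\leq k^2\ln(\rho/|x|)$, and the same holds for $y$,
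$$
\cL\ln|z|=\Re\frac{b(x)-b(y)}z=k\,\Re\Big[\frac\mu z\Big(\frac1{\bar x}-\frac1{\bar y}\Big)\Big]+O(k^2\Lambda).
$$
The first derivatives of $\ln\rho$, $U$, and $Q$ in $x$ and $y$ are $O((\rho m)^{-1/2})$. Also $\Delta Q=O(\rho^{-2})$ and $|b(x)|+|b(y)|\leq Nk/m$. So \eqref{k} gives
$$
\cL(\Theta-\ln|z|)=\tfrac12k\Delta U+6k\Lambda+O(k^2\Lambda).
$$
By \eqref{lap} we get $\cL\Theta=k\Lambda+O(k^2\Lambda)$, which implies \eqref{theta}.

Now let $\nu\leq1/4$. In this region
$$
l:=\ln\frac\rho{|x|}=2\ln\big(1+|1-\xi|^{1/2}\big),\qquad U=\Re\Big[\frac{\mu(1-\xi)\ln|1-\xi|}\xi\Big]-5l
$$
are smooth functions of $(\nu,\omega)$ up to $\nu=0$. Write $\mu e^{2i\omega}=X+iY$. At $\nu=0$ we have $l=\ln4$, $U={\rm const}-X/2$, and $\partial_\omega U=Y$. In the variables $(s,\nu,\omega)$, with $\partial=\partial_s+\nu\partial_\nu$,
$$
|x|^2\cL=\tfrac12\partial^2+\tfrac12\partial_\omega^2+\frac5s\,\partial+\frac6s\,\partial_\omega+(\Re B)\nu\partial_\nu-(\Im B)\partial_\omega,
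$$
where
$$
B=|x|^2\,\frac{b(x)-b(y)}z=\frac\mu\xi\Big(\frac1s-\frac1{(1-\bar\xi)(s-\ln|1-\xi|)}\Big).
$$
Let $\approx$ denote equality up to $O(k^2\nu+k^3)$. Since $1/s=k-lk^2+O(k^3)$,
$$
B\approx kB_1+k^2\big(\tfrac12\mu+(\tfrac12+\ln4)(X+iY)\big),
$$
where $B_1=\mu|x|^2(1/\bar x-1/\bar y)/z=-(X+iY)+O(\nu)$. Note that $\ln\rho=l-s$, that $|x|^2\Lambda$ is comparable to $\nu^2$, and that $\partial l$, $\partial_\omega l$, and $\partial U$ are $O(\nu)$. Using \eqref{lap} and \eqref{k}, we find
\begin{align*}
|x|^2\cL\ln|z|&\approx k\Re B_1+k^2\big(-\tfrac52+(\tfrac12+\ln4)X\big),\\
|x|^2\cL(kU)&\approx-k\Re B_1-5k|x|^2\Lambda+k^2(6+Y)Y,\\
|x|^2\cL(6\ln k)&\approx6k|x|^2\Lambda+6k^2(\tfrac12-5),\\
|x|^2\cL(k^2Q)&\approx\tfrac12k^2Q_0''(\omega).
\end{align*}
The sum of the right-hand sides is $k|x|^2\Lambda+k^2(\Pi+\frac12Q_0'')$, where
$$
\Pi(\omega)=-\tfrac{59}2+(\tfrac12+\ln4)X+6Y+Y^2 .
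$$
The mean value of $Y^2$ is $|\mu|^2/2=61/2$, so that of $\Pi$ is $1$. We can therefore choose $Q_0$ with $\Pi+\frac12Q_0''=1$. Then, for small $R$,
$$
|x|^2\cL\Theta\geq ck\nu^2+k^2-N(k^2\nu+k^3)\geq k^2-Nk^3\geq k^2/2 .
$$
This proves \eqref{theta}.

Next we justify It\^o's formula for $\Theta$ as long as $z_t\neq0$. For $z\ne0$ the function $\Theta$ is a smooth function of $x$, $y$, $|x|^{1/2}$, $|y|^{1/2}$, $x\ln|x|$, and $y\ln|y|$. So it suffices to consider $|x|^{1/2}$ and $x\ln|x|$. Replace $|x|$ in them with $|x|_\varepsilon=(|x|^2+\varepsilon^2)^{1/2}$. In $B_R$
$$
L|x|_\varepsilon^{1/2}\geq\big(\tfrac18-\tfrac52\kappa(x)\big)|x|_\varepsilon^{-3/2}\geq\tfrac1{10}|x|_\varepsilon^{-3/2},
$$
whence $E\int_0^\tau|x_t|^{-3/2}\,dt<\infty$. Both regularized functions $f$ satisfy $|Lf|+|Df|^2\leq N|x|^{-3/2}$, and we can let $\varepsilon\downarrow0$ by dominated convergence.

Since $|z|\leq\rho$, we have $k\geq1/\ell$, and so $-2\ell\leq\Theta\leq-\ell/2$ for small $R$. By \eqref{theta}, until $z_t$ vanishes, $\Theta(x_t,y_t)$ is bounded below by a continuous local martingale. The latter is a time changed Wiener process and cannot tend to $-\infty$. Hence $z_t\neq0$ on $[0,\tau]$.

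Finally, take $\Phi=-1/\Theta$. Then $0\leq\Phi\leq2/\ell$, and by convexity
$$
\cL\Phi\geq\Theta^{-2}\cL\Theta\geq c\ell^{-4}/(\rho m).
$$
If $|x|\geq e^4|z|$, then $\cL\chi\leq0$. Otherwise $|z|\geq c\rho$ and $\cL\chi\leq N\ell^{-8}/(\rho m)$. Thus $\cL(\Phi-\chi)\geq0$, and the lemma is proved.

\smallskip
Suppose now that one of the equations has a strong solution $x=F(w)$ on $[0,2]$ starting from the origin. Let $w^\varepsilon$ be obtained from $w$ by replacing its increments on $[0,\varepsilon]$ with those of an independent Wiener process, and put $y=F(w^\varepsilon)$. The processes $w^\varepsilon$ all have the law of $w$ and converge to $w$. By Lusin's theorem, $\sup_{t\leq2}|x_t-y_t|\to0$ in probability as $\varepsilon\downarrow0$.

The variables $x_\varepsilon$ and $y_\varepsilon$ are independent and tend to zero in probability. By \eqref{kr} they have densities for almost all $\varepsilon$, and for those $\varepsilon$ they differ (a.s.). After time $\varepsilon$ both $x$ and $y$ are driven by $w$. Apply Lemma \ref{apart}, conditionally on the past, to $(x_{\varepsilon+t},y_{\varepsilon+t})$ on the event $x_\varepsilon,y_\varepsilon\in B_R$, and take expectations. The right-hand side of \eqref{ap} tends to zero with $\varepsilon$. On the other hand, $E\tau\leq R^2$ by \eqref{rad}, so with conditional probability at least $1-R^2$ one of the two solutions is on $\partial B_R$ at time $\varepsilon+\tau$. Hence the lower limit of the left-hand side is at least $(1-R^2)\kappa^7(R)>0$. This is a contradiction.

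Finally, suppose that there is a strong solution starting from some $x_0$. Outside $B_{R/2}$ the coefficients are smooth, bounded, and nondegenerate, so the solution reaches $\bar B_{R/2}$ with positive probability. From there, by \eqref{rad}, it hits the origin before $\partial B_R$ with probability at least $1-\kappa^7(R/2)/\kappa^7(R)>0$. The hitting time $\tau_0$ of the origin is an $\{\cF^w_t\}$-stopping time. On $\{\tau_0<\infty\}$ the process $w_{\tau_0+t}-w_{\tau_0}$ is a Wiener process independent of $\cF^w_{\tau_0}$. Freezing the path of $w$ up to $\tau_0$, we obtain a strong solution starting from the origin, which is impossible. The theorem is proved.

\begin{thebibliography}{99}

\bibitem{Ar} D.G. Aronson, {\em Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.

\bibitem{BFGM} L. Beck, F. Flandoli, M. Gubinelli, and M. Maurelli, {\em Stochastic ODEs and stochastic linear PDEs with critical drift: regularity, duality and uniqueness}, Electron. J. Probab. 24 (2019), No. 136.

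\bibitem{BKRS} V.I. Bogachev, N.V. Krylov, M. R\"ockner, and S.V. Shaposhnikov, ``Fokker--Planck--Kolmogorov equations'', Amer. Math. Soc., 2015.

\bibitem{BK} S.E. Boutiah and D. Kinzebulatov, {\em Strong solutions of SDEs with critical discontinuities in diffusion coefficients}, arXiv:2608.28528.

\bibitem{BD} A. Budhiraja and P. Dupuis, ``Analysis and approximation of rare events'', Springer, 2019.

\bibitem{CJ} N. Champagnat and P.-E. Jabin, {\em Strong solutions to stochastic differential equations with rough coefficients}, Ann. Probab. 46 (2018), 1498--1541.

\bibitem{CF} F. Chiarenza and M. Frasca, {\em A remark on a paper by C. Fefferman}, Proc. Amer. Math. Soc. 108 (1990), 407--409.

\bibitem{CR} R. Coifman and R. Rochberg, {\em Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.

\bibitem{CD} G. Crippa and C. De Lellis, {\em Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

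\bibitem{GS} D. Gilbarg and J. Serrin, {\em On isolated singularities of solutions of second order elliptic differential equations}, J. Analyse Math. 4 (1955/56), 309--340.

\bibitem{HR} E. Hess-Childs and K. Rowan, {\em Sharp pathwise nonuniqueness for additive SDEs}, arXiv:2604.23883.

\bibitem{KM} D. Kinzebulatov and K.R. Madou, {\em Strong solutions of SDEs with singular (form-bounded) drift via R\"ockner--Zhao approach}, Stoch. Dyn. 24 (2024), No. 2450050.

\bibitem{Kr_77} N.V. Krylov, ``Controlled diffusion processes'', Springer, 1980.

\bibitem{Kr_86} N.V. Krylov, {\em On estimates of the maximum of a solution of a parabolic equation and estimates of the distribution of a semimartingale}, Mat. Sb. 130 (1986), 207--221.

\bibitem{Kr_Ld} N.V. Krylov, {\em On stochastic equations with drift in $L_d$}, Ann. Probab. 49 (2021), 2371--2398.

\bibitem{Kr_ell} N.V. Krylov, {\em Elliptic equations with VMO $a$, $b\in L_d$, and $c\in L_{d/2}$}, arXiv:2004.01778.

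\bibitem{Kr_W} N.V. Krylov, {\em On strong solutions of It\^o's equations with $a\in W^1_d$ and $b\in L_d$}, Ann. Probab. 49 (2021), 3142--3167; arXiv:2007.06040.

\bibitem{Kr_M} N.V. Krylov, {\em On strong solutions of It\^o's equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$}, arXiv:2111.13795.

\bibitem{Kr_A} N.V. Krylov, {\em On the parabolic Adams theorem and its applications to diffusion processes}, arXiv:2602.08130.

\bibitem{Kr_book} N.V. Krylov, ``Stochastic It\^o equations and parabolic second-order equations with singular drift'', arXiv:2605.03236.

\bibitem{KR} N.V. Krylov and M. R\"ockner, {\em Strong solutions of stochastic equations with singular time dependent drift}, Probab. Theory Related Fields 131 (2005), 154--196.

\bibitem{LZ} D. Luo and G. Zhao, {\em Strong solvability and its failure for critical SDEs}, arXiv:2610.41128.

\bibitem{MV} V.G. Maz'ya and I.E. Verbitsky, {\em Capacitary inequalities for fractional integrals, with applications to partial differential equations and Sobolev multipliers}, Ark. Mat. 33 (1995), 81--115.

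\bibitem{RZ} M. R\"ockner and G. Zhao, {\em SDEs with critical time dependent drifts: strong solutions}, arXiv:2103.05803.

\bibitem{Ts} B.S. Tsirelson, {\em An example of a stochastic differential equation having no strong solution}, Theory Probab. Appl. 20 (1975), 416--418.

\bibitem{Ve} A.Yu. Veretennikov, {\em On strong solutions and explicit formulas for solutions of stochastic integral equations}, Mat. Sb. 111 (1980), 434--452.

\bibitem{YW} T. Yamada and S. Watanabe, {\em On the uniqueness of solutions of stochastic differential equations}, J. Math. Kyoto Univ. 11 (1971), 155--167.

\bibitem{Zh} X. Zhang, {\em Stochastic homeomorphism flows of SDEs with singular drifts and Sobolev diffusion coefficients}, Electron. J. Probab. 16 (2011), 1096--1116.

\bibitem{Zv} A.K. Zvonkin, {\em A transformation of the phase space of a diffusion process that removes the drift}, Mat. Sb. 93 (1974), 129--149.

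\end{thebibliography}

\end{document}
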